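\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{A Virtual Class for Moduli Spaces of Monopoles\\
and Its Application to Instanton Invariants of Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\done}{q.e.d.\vskip 0.1in}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
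\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ad}{\mathrm{ad}}
\begin{document}
\maketitle

\section{Introduction}
\subsection{Monopoles with a General Gauge Group}
We prove that, for every simple gauge group except $E_8$, the instanton invariants of a simply connected four-manifold with $b^+>1$ vanish when its Seiberg--Witten invariants do. The proof has two parts. In \S3 and \S4 we compare moduli spaces of non-abelian monopoles without describing neighborhoods of their lower strata. In \S5 we apply the comparison to each simple group.

The usual route from Donaldson theory to Seiberg--Witten theory is the $SO(3)$-monopole cobordism (\cite{PT}, \cite{FL}). Its difficulty is that the Seiberg--Witten solutions lie in lower strata of the Uhlenbeck compactification, as do the reducibles in the Kotschick--Morgan conjecture. Chen \cite{Ch} treats such strata in rank two by resolving the bubble tree compactification. Feehan and Leness use gluing maps, whose required properties are a hypothesis in \cite{FL}. On projective surfaces one can use sheaves instead (\cite{Mo}, \cite{GNY}). Zentner \cite{Ze} began the corresponding program for Kronheimer's $PU(N)$ invariants \cite{Kr}.

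For orthogonal and exceptional groups there is a more basic difficulty. The quadratic term of the monopole equations has nontrivial zeros. So there is no a priori bound on the spinor, and no Uhlenbeck compactness.

We deal with this by measuring the non-compact end. Let the spinor take values in a representation $V$, twisted by a line bundle $L$ with large self-dual curvature. Along the end, an invariant polynomial of degree $d$ turns the spinor into an almost holomorphic section of $L^d$. The end can therefore be removed by imposing about $\sum d_i^2\cdot L^2/2$ equations, where the $d_i$ are the degrees of the basic invariants. The index of the Dirac operator is about $\dim V\cdot L^2/2$. So we can afford these equations if
\begin{equation}\label{TL}
\sum d_i^2<\dim V .
\end{equation}
This is the inequality of the Tsen--Lang theorem for the function field of a surface \cite{La}. Every simple group other than $E_8$ has a representation satisfying it.

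For the lower strata we keep the virtual class in compactly supported cohomology, and study it one level at a time. The configuration spaces have no odd rational homology, so different levels cannot cancel. No gluing map for bubbles is needed.

\subsection{Witten's Conjecture for Simple Lie Groups}
Let $X$ be a smooth, closed, oriented, simply connected four-manifold with $b^+\geq2$. Let $G$ be a compact, simple, simply connected Lie group. The formulas predicted by Witten \cite{W} for $SU(2)$ and by Mari\~no and Moore \cite{MM} in higher rank lead to the following statement.
\vskip 0.1in
\noindent{\bf Conjecture (Witten, Mari\~no--Moore): }{\it The Donaldson invariants of $X$ with gauge group $G$ are given by universal homogeneous expressions in its Seiberg--Witten invariants. In particular they vanish when the latter do.}
\vskip 0.1in
To give this a meaning one has to avoid reducible connections. We blow up $X$ once, and use the singular instantons of Kronheimer and Mrowka \cite{KM}, with a generic holonomy of finite order around the exceptional sphere. The invariants are defined in \S3.3.

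\begin{theorem}\label{main}
Let $G$ be $SU(N)$, $Sp(N)$, $Spin(N)$ with $N\geq7$, $G_2$, $F_4$, $E_6$ or $E_7$. If the Seiberg--Witten invariants of $X$ vanish, then the virtual class of the moduli space of ideal $G$-instantons is zero in every charge. Hence all Donaldson invariants of $X$ with gauge group $G$ vanish.
\end{theorem}

The standard vanishing theorems of Seiberg--Witten theory now give

\begin{corollary}
For these groups the Donaldson invariants of $X$ vanish in each of the following cases:
\begin{enumerate}
\item $b^+$ is even;
\item $X$ has a metric of positive scalar curvature;
\item $X$ is a connected sum of two manifolds with $b^+>0$;
\item $X$ contains an embedded surface of genus $g\geq1$ and self-intersection greater than $2g-2$.
\end{enumerate}
\end{corollary}
When $G$ has even rank its moduli spaces are always even-dimensional, so the first case is not a matter of parity.

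Theorem \ref{main} is the second sentence of the conjecture. We do not prove the universal formula, and we prove no non-vanishing theorem. The case of $E_8$ remains open: its smallest representation has dimension $248$, while $\sum d_i^2=2608$. It was also the last case of Serre's Conjecture II for function fields of surfaces \cite{dJHS}.

\subsection{Sources}
The circle action on monopoles and the use of a large twist come from \cite{PT}, \cite{FL} and \cite{Mo}. Blowing up to avoid reducibles is a device of Morgan and Mrowka. Our thickenings are a variant of virtual neighborhoods and of Pardon's implicit atlases \cite{Pa}, and our perturbations resemble those of \cite{Kr}. The idea of discarding fixed loci whose rational classes vanish appears in the recent preprint \cite{ST} on simple type. In \S4.2 we use an estimate in the manner of Taubes \cite{Ta}, together with Demailly's eigenvalue count \cite{De}.

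\section{Background}
We refer to \cite{DK} and \cite{KM} for the standard material. All homology has rational coefficients.

Fix a maximal torus $T\subset G$ and an element $\tau\in T$ of finite order $n$. We assume that $\tau$ is {\it generic}: $\xi(\tau)\neq1$ for all $\xi$ in a finite, Weyl-invariant set $\Xi$ of nontrivial characters. The set $\Xi$ depends only on $G$. It contains the roots, and is specified before lemma \ref{red}.

Let $M=X\#\overline{\mathbb{CP}}^2$, regarded as an orbifold with isotropy $\Z/n$ along the exceptional sphere $\Sigma$. Choose a generic orbifold metric, so that no nonzero rational class has an anti-self-dual harmonic representative (\cite[\S4.3]{DK}).

A {\it Levi subgroup} $H\subset G$ is the centralizer of a subtorus of $T$. An {\it $H$-bundle} is an orbifold principal bundle $Q\to M$ whose isotropy along $\Sigma$ is conjugate in $G$ to $\tau$. Its charge is $\kappa(Q)=\int|F^-|^2-|F^+|^2$. We scale the inner product on $\g$ so that all charges on $M$, $S^4$ and $S^4/\Z_n$ are integers, and we use it to identify $\h$ with $\h^*$.

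A {\it theory} is a pair $(H,R)$, where $R=\bigoplus R_i$ is a unitary representation of $H$ with a chosen decomposition into irreducibles. A one-dimensional summand is called a {\it singlet}. The hyperk\"ahler moment map is
$$
\mu=(\mu_{\mathbb R},\mu_\C):\ S^+\otimes R=R\oplus R^*\longrightarrow\Lambda^+\otimes\h=\h\oplus\h_\C .
$$
The action of $Sp(1)$ on $S^+$ rotates its three real components. The theory is {\it proper} if $\mu^{-1}(0)=\{0\}$, that is, if $|\mu(\Phi)|\geq c|\Phi|^2$.

A {\it twisting} is a choice of orbifold spin$^c$ structure $W_i^\pm$, with connection, for each $R_i$. A configuration consists of a connection $A$ on $Q$ and a section $\Phi$ of $\bigoplus W_i^+\otimes R_i$, both of class $L^p_1$ with $p>4$. The monopole equations are
\begin{equation}\label{eq}
\mathcal S(A,\Phi):=(F_A^+-\mu(\Phi),\,D_A\Phi)=0 .
\end{equation}
We normalize $\mu$ so that $F_A$ contributes $\langle F_A^+,\mu(\Phi)\rangle$ to $\langle D_A^*D_A\Phi,\Phi\rangle$. Solutions then satisfy
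\begin{equation}\label{wz}
\tfrac12d^*d|\Phi|^2+|\nabla_A\Phi|^2+|\mu(\Phi)|^2\leq C|\Phi|^2 ,
\end{equation}
where $C$ is linear in bounds for the curvatures of the metric and the twisting. In a proper theory this bounds $|\Phi|$. The theory $(G,0)$ is that of instantons.

Let $\cB_Q$ be the space of configurations modulo the gauge group $\cG_Q$, and let $\ind(Q)$ be the index of (\ref{eq}). Fix an integer $k$ and an $H/[H,H]$-bundle. The space of {\it ideal configurations} is
$$
\cX=\coprod_{\kappa(Q)+\ell=k}\cB_Q\times\Sym^\ell M ,
$$
where $Q$ runs over the bundles that induce the given one. We call $\ell$ the {\it level}. A sequence $(A_j,\Phi_j,\mathbf x_j)$ converges to $(A,\Phi,\mathbf x)$ if:
\begin{itemize}
\item the measures $|F_{A_j}|^2+\delta_{\mathbf x_j}$ converge weakly to $|F_A|^2+\delta_{\mathbf x}$;
\item $\|\Phi_j\|_{L^2}\to\|\Phi\|_{L^2}$;
\item up to gauge, the configurations converge in $L^p_{1,\mathrm{loc}}$ away from $\mathbf x$.
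\end{itemize}
This is the usual separable metrizable topology. A star denotes the open subset where the stabilizer is finite. Points outside it are {\it reducible}. Let $\cZ\subset\cX$ be the zero set of $\mathcal S$.

\begin{lemma}\label{cpt}
Let $z_j\in\cX$ have $\|\Phi_j\|_{L^2}$ and $\|\mathcal S(z_j)\|_{L^\infty}$ bounded. Then $|\Phi_j|$ is uniformly bounded. A subsequence converges as above, except that the $L^p_1$ convergence may be only weak. It is strong if $\mathcal S(z_j)$ converges in $L^p$. If the limit has the same level as the $z_j$, the convergence holds on all of $M$.
\end{lemma}
\pf Pair the Weitzenb\"ock formula with $|\Phi|^q\Phi$ and drop the nonnegative term $|\mu|^2|\Phi|^q$. Moser iteration then bounds $|\Phi_j|$. So $F^+_{A_j}$ is uniformly bounded, and the energy is bounded. Uhlenbeck's compactness and removable singularity theorems apply (\cite{DK}, \cite{U}), equivariantly in orbifold charts. Since $F^+$ does not concentrate, the energy lost at a point equals the charge lost there, which is an integer. The remaining statements are the elliptic estimates in Coulomb gauge. \done

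In particular $\cZ$ is compact for a proper theory. We shall also use the deformations
\begin{equation}\label{def}
F_A^+=\mu(\Phi)-\epsilon\,\pi\mu(\Phi')+\epsilon\eta,\qquad D_A\Phi=0,\qquad 0\leq\epsilon\leq1 .
\end{equation}
Here $\eta$ is a self-dual form with values in the center of $\h$. Either $\pi=0$, or $R=R'\oplus\chi$ has a singlet $\chi$, the spinor is $\Phi=(\Phi',\phi)$, and $\pi$ is the orthogonal projection of $\h$ onto the line spanned by $\chi$.

For a given $G$, only finitely many theories occur in this paper. For each of them, consider the nonzero subspaces of $\mathrm{Lie}\,T$ which are intersections of kernels of roots of $H$ and weights of $R$. We put into $\Xi$ one nontrivial character from each such subspace, with its Weyl translates.

\begin{lemma}\label{red}
The equations (\ref{eq}) have no reducible solutions. The same holds for (\ref{def}), for all $\epsilon$, after a generic harmonic form is added to $\eta$.
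\end{lemma}
\pf A stabilizer commutes with the isotropy along $\Sigma$, so we may assume that it lies in $T$. Its Lie algebra is the common kernel of the roots and weights that vanish on it. So if it is nonzero, it contains some $\xi\in\Xi$.

The connection reduces to the centralizer of $\xi$, and $\xi$ defines an orbifold line bundle with curvature $\langle F_A,\xi\rangle$. Its isotropy along $\Sigma$ is nontrivial and $\Sigma^2=-1$. So its degree on $\Sigma$ is not an integer, and our choice of metric gives $\langle F_A^+,\xi\rangle\neq0$. But $\langle\mu(\Phi),\xi\rangle=0$, because $\xi$ fixes $\Phi$. This proves the first statement.

For (\ref{def}), put $\xi_\epsilon=\xi$ if $\pi\xi=0$. Otherwise $\phi=0$, and we put $\xi_\epsilon=\pi\xi+(1-\epsilon)(\xi-\pi\xi)$. In both cases $\langle F_A^+-\epsilon\eta,\xi_\epsilon\rangle=0$. If $\epsilon=0$, or if $\xi_\epsilon$ has no central component, this has just been excluded. Otherwise it imposes $b^+\geq2$ conditions on $\eta$, depending on the one parameter $\epsilon$ and on countably many discrete choices. \done

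\section{Thickenings and the Virtual Class}
In \S3.1 we define the group that contains the virtual class. We compute it level by level in \S3.2, and extract numerical invariants in \S3.3.

\subsection{Thickenings}
Let $y\in M\setminus\Sigma$. Parallel transport of a frame at $y$ along minimal geodesics trivializes $Q$ almost everywhere. It identifies the target of $\mathcal S$ with the fixed Banach representation
$$
\cE=L^p\Big(M\setminus\Sigma;\ \Lambda^+\otimes\h\ \oplus\ \bigoplus W_i^-\otimes R_i\Big)
$$
of $H$. Almost every such geodesic misses a given finite set not containing $y$. So along a sequence as in lemma \ref{cpt}, with no bubble at $y$, these trivializations converge almost everywhere.

A {\it chart} consists of:
\begin{itemize}
\item an open set $U\subset\cX^*$ with no bubbles at $y$;
\item a reduction, over $U$, of the frames at $y$ to a finite subgroup $\Gamma\subset H$;
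\item a function $\rho:\cX^*\to[0,1]$ with support in $U$.
\end{itemize}
The reduction and $\rho$ are continuous, and smooth on each level.

Every $z\in\cX^*$ lies in a chart with $\rho(z)>0$. Indeed, its stabilizer $\Gamma$ is the stabilizer of finitely many holonomies and transported values of $\Phi$, along paths from $y$ that avoid the bubble points of $z$. These define an equivariant map to a finite-dimensional representation of $H$, where we apply the slice theorem. For $\rho$ we use a cutoff function of this map and of the energies of finitely many small balls covering the paths.

By the usual partition of unity argument there is a countable, locally finite family of charts whose sets $\{\rho>0\}$ cover $\cX^*$.

A {\it stabilization} on a chart is a finite-dimensional complex representation $E$ of $\Gamma$, with an equivariant real-linear map $\sigma:E\to\cE\cap L^\infty$. A {\it system} is a countable collection of stabilizations $(U_i,\Gamma_i,\rho_i,E_i,\sigma_i)$ on such a family of charts, whose images span a dense subspace of $\cE$ for each chart.

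For a finite set $I$ of indices, the {\it thickening} $\cT_I$ is the space of gauge classes of $(z,(e_i)_{i\in I})$ with $z\in\cX^*$ and
$$
\mathcal S(z)=\sum_{i\in I}\rho_i(z)\,\sigma_i(e_i).
$$
If $z\in U_i$, then $e_i$ lies in the fiber of the bundle associated with $E_i$. If $z\notin U_i$, then $e_i$ is only a point of $E_i/\Gamma_i$. At such $z$, convergence of $e_i$ means convergence of its image in $E_i/\Gamma_i$.

Along a sequence with $\|\Phi\|_{L^2}$ and the $e_i$ bounded, the right hand side is bounded and has a subsequence converging almost everywhere, hence in $L^p$. By lemma \ref{cpt}, $\cT_I$ is locally compact and Hausdorff, and each of its levels has the topology induced from $\cB_Q\times\Sym^\ell M$. Note that $\cT_\emptyset=\cZ$.

The subspace $\cT_I\subset\cT_{I\cup\{i\}}$ is the preimage of the vertex of $E_i/\Gamma_i$. The Thom class of $E_i$ descends to this quotient. Its pull-back is a class with supports in $\cT_I$, and so defines a Gysin map in compactly supported sheaf cohomology. For locally closed $Y\subset\cX^*$ put
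$$
\V^j(Y)=\varinjlim_I H_c^{j+r_I}(\cT_I|_Y),\qquad r_I=\sum_{i\in I}\dim_{\mathbb R}E_i .
$$
These groups inherit the long exact sequence of a closed subset, the Mayer--Vietoris sequence for open sets, and continuity under increasing open unions.

\begin{definition}
For a proper theory, the \emph{virtual class} $[\cZ]\in\V^0(\cX^*)$ is the image of $1\in H^0_c(\cZ)$. The theory is \emph{null} if $[\cZ]=0$ for all twistings and all choices of $k$ and of the $H/[H,H]$-bundle.
\end{definition}
If the center of $H$ acts on $R$ with infinite kernel, then $\cX^*$ is empty and the theory is null. We leave this case aside from now on.

\subsection{The Levels}
Let $o$ be the orientation system of the determinant line of $\mathcal S$.

\begin{prop}\label{lev}
Let $S$ be a suborbifold of $\Sym^\ell M$, and let $Y$ be open in $\cB_Q^*\times S$. Then
$$\V^j(Y)\cong H_{\ind(Q)+\dim S-j}(Y;o).$$
The isomorphism is Poincar\'e duality on the thickenings, followed by projection to $Y$.
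\end{prop}
\pf Call $Y$ {\it small} if it lies in a slice and in one set $\{\rho_{i_0}>0\}$, and if for each chart either $Y\subset U_i$ or $\rho_i=0$ on $Y$. Small sets form a basis, and their open subsets are small.

{\it Step 1, reduction to orbifolds.} Over a small set, forget the coordinates $e_i$ with $Y\not\subset U_i$. They do not enter the equation. The fibers of this projection are quotients of complex vector spaces by finite groups, and the Thom class generates their compactly supported cohomology. So the projection only shifts $H_c^*$.

What remains is the zero set of a smooth Fredholm section. It is an orbifold on the {\it regular part}, where the linearization is onto. By density, every compact subset of a thickening is regular in a larger one. So we may compute $\V$ from the regular parts. There the Gysin maps are Poincar\'e dual to the inclusions.

For general $Y$, the fundamental classes obtained over small sets agree on overlaps. Top-degree Borel--Moore homology is a sheaf, so they patch to a class on the regular part of $\cT_I|_Y$. Cap product with this class defines the stated map, naturally in $Y$.

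{\it Step 2, small sets.} We use the following fact \cite{Mu}. Let $f:N\to\cE$ be a smooth Fredholm map, and let $E^{(m)}$ be increasing finite-dimensional subspaces with dense union. Let $N_m$ be the part of $f^{-1}(E^{(m)})$ where $f$ is transverse to $E^{(m)}$. Then $\varinjlim H_*(N_m)=H_*(N)$.

Indeed, near a compact polyhedron in $N$, the map $f$ is a submersion to $\cE/E^{(m_0)}$ for some $m_0$. Approximate $f$ on the polyhedron by a map into some $E^{(m)}$, and lift the short homotopy. This moves the polyhedron into $N_m$. A subpolyhedron already in $N_{m_0}$ can be kept fixed.

Now fix finitely many stabilizations on charts other than that of $i_0$. Apply the fact to $f=\rho_{i_0}^{-1}(\mathcal S-\sum\rho_i\sigma_i(e_i))$, on the product of the slice with these $E_i$. Take invariants of the finite stabilizer, and pass to the limit over the fixed stabilizations. This proves the proposition for small $Y$.

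{\it Step 3, general sets.} The Mayer--Vietoris sequences give the result for finite unions of small sets, and continuity gives it for all $Y$. \done

\begin{corollary}\label{par}
Let $\cX^*_\ell$ be the level $\ell$, and let $\cX^*_{\geq\ell}$ be the closed set of levels at least $\ell$.
\begin{enumerate}
\item The sequence $0\to\V(\cX^*_\ell)\to\V(\cX^*_{\geq\ell})\to\V(\cX^*_{\geq\ell+1})\to0$ is exact.
\item The group $\V(\cX^*)$ and the class $[\cZ]$ do not depend on the system.
\item Suppose that lemma \ref{cpt} holds uniformly for a deformation (\ref{def}) with generic $\eta$, and that its solutions have $\Phi$ uniformly bounded. Then $[\cZ]$ vanishes at $\epsilon=0$ if and only if it vanishes at $\epsilon=1$.
\end{enumerate}
\end{corollary}
\pf The reducibles have infinite codimension, so $\cB^*_Q$ has the homology of $B\cG_Q$. Up to homotopy, $M$ is obtained by attaching a $4$-cell to a wedge of $\Sigma$ with other $2$-spheres. Along $\Sigma$, gauge transformations take values in $T$. So $\pi_j(\cG_Q)$ is built from $\pi_j(T)$, $\pi_{j+2}(T)$, $\pi_{j+2}(H)$ and $\pi_{j+4}(H)$, and it is finite for even $j$.

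Hence the universal cover of $B\cG_Q$ is a finite cover with no odd homology. So $H_{\mathrm{odd}}(\cB^*_Q\times\Sym^\ell M;o)=0$.

Every $Q$ is obtained from a $T$-bundle by changing the instanton numbers at a smooth point. So $\ind(Q)\equiv(1+b^+)\dim T$ modulo $2$. Thus the groups $\V$ of all levels lie in degrees of a single parity. The sets of level less than $\ell$ form an open exhaustion, so the same is true of $\V(\cX^*_{\geq\ell})$. This proves (1).

For (2), compare each of two systems with their union. The comparison is an isomorphism on each level, and hence on $\cX^*$.

For (3), make the construction over $[0,1]$. The proof of proposition \ref{lev}, with Lefschetz duality, shows that $\V$ vanishes over a half-open interval. So restriction to either end is an isomorphism, and it carries the virtual class of the family to that of the end. \done

By (1), a nonzero class in $\V(\cX^*)$ has a {\it leading term}. There is a largest $\ell$ for which its restriction to $\cX^*_{\geq\ell}$ is nonzero, and this restriction is a nonzero element of $\bigoplus_QH_*(\cB_Q^*\times\Sym^\ell M;o)$.

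\subsection{The Donaldson Invariants}
Take the theory $(G,0)$ and a bundle $P$ of charge $k$ and index $d$. Let $\overline\cB_P\subset\cX^*$ consist of $\cB_P^*$ and the ideal connections whose bundles are obtained from $P$ by splitting off instanton bundles on $S^4$ or $S^4/\Z_n$ at the bubble points. This set is closed in each thickening.

A bubble lowers the index by at least $8$ off $\Sigma$, and by at least $4$ on $\Sigma$ (\cite[\S2]{KM}). So $\overline\cB_P\setminus\cB^*_P$ is a union of strata $\cB^*_Q\times S$ with $\ind(Q)+\dim S\leq d-2$. By proposition \ref{lev},
$$\V^d(\overline\cB_P)=\V^d(\cB_P^*)=H_0(\cB_P^*;o),$$
and an orientation of the moduli space identifies this group with $\mathbb Q$. The {\it Donaldson invariant} of a class $z\in H^d(\overline\cB_P)$ is the number
$$z\cdot[\cZ]\big|_{\overline\cB_P}.$$
The usual choice of $z$ is a polynomial in the classes $p_1/h$, $h\in H_2(M)$, extended over the lower strata as in \cite{DK}. When the moduli space is regular, this is the evaluation of $z$ on its Uhlenbeck closure. The same dimension count over a generic path of metrics shows that the number does not depend on the metric.

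All these numbers vanish if $(G,0)$ is null.

\section{Adding a Spinor}
We compare a theory $(H,R)$ with the other fixed loci of a circle acting on $(H,R\oplus V)$. The end of the larger moduli space is removed in \S4.2, and the comparison is made in \S4.3. The Seiberg--Witten invariants enter only in \S4.4.

\subsection{Admissible Representations}
Let $V$ be an irreducible representation of $H$. The circle acts on $R\oplus V$ by scaling $V$.

\begin{definition}
We call $V$ \emph{admissible} for $(H,R)$ if there are finitely many $H$-invariant polynomials $f_i$ on $(R\oplus V)\oplus(R\oplus V)^*$, each homogeneous in every summand, such that:
\begin{enumerate}
\item $f_i$ has weight $d_i\neq0$ for the circle;
\item the only common zero of the $f_i$ on $\mu^{-1}(0)$ is $0$;
\item $\sum_{d_i>0}d_i^2<\dim V$.
\end{enumerate}
\end{definition}
For a rational cocharacter $\lambda$ of $T$, let $H_\lambda$ be its centralizer in $H$. Let $R_\lambda$ be the sum of the $\lambda$-weight $0$ subspace of $R$ and the $\lambda$-weight $1$ subspace of $V$. We call $(H_\lambda,R_\lambda)$ a {\it fixed theory}. The center of $H_\lambda$ acts with finite kernel for only finitely many $\lambda$, because $\lambda$ is then determined by the roots of $H_\lambda$ and the weights of $R_\lambda$.

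The $f_i$ vanish on $R_\lambda\oplus R_\lambda^*$. So if $V$ is admissible, all fixed theories are proper. The fixed theory for $\lambda=0$ is $(H,R)$.

Fix a nonzero self-dual harmonic form $\omega$, and put
$$\upsilon=\frac1{8\pi^2}\int_M\omega\wedge\omega>0 .$$
For each integer $t>0$, choose an integral class within bounded distance of $t[\omega]/2\pi$. This gives a line bundle $L_t$ with harmonic curvature $-it\omega+O(1)$. Keep the twisting of $R$ fixed, and twist $V$ by $W\otimes L_t$ for a fixed spin$^c$ structure $W$. For each fixed $Q$, the Dirac operator on $V$ has complex index
\begin{equation}\label{index}
i(Q)=\dim V\cdot\upsilon t^2+O(t).
\end{equation}
We write $\cX_t$ and $\cZ_t$ for the spaces of this enlarged theory.

\subsection{Removing the End}
\begin{prop}\label{end}
Let $V$ be admissible and $\epsilon>0$. For large $t$ there are a representation $\C^N$ of the circle with no zero weight, and a continuous equivariant map $g:\cZ_t\to\C^N$, such that $g^{-1}(0)$ is compact and
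$$N\leq\Big(\sum_{d_i>0}d_i^2+\epsilon\Big)\upsilon t^2 .$$
\end{prop}
\pf Unmarked norms are $L^2$ norms, and constants are independent of $t$. By lemma \ref{cpt} it is enough to make $g$ nonzero wherever $\|\Phi\|$ is large.

{\it Step 1, normalizing the invariants.} In (\ref{wz}) the constant is now $O(t)$. Hence
\begin{equation}\label{en}
\|\nabla\Phi\|^2+\|\mu(\Phi)\|^2\leq Ct\|\Phi\|^2 .
\end{equation}
For $0<\delta\leq1$ define
$$m_\delta(x)^2=t^2\int_Me^{-2\delta\sqrt t\,\mathrm{dist}(x,y)}|\Phi(y)|^2\,dy .$$
Then
\begin{equation}\label{maj}
|\Phi|\leq Cm_\delta,\qquad|dm_\delta|\leq\delta\sqrt t\,m_\delta,\qquad\|m_\delta\|\leq C_\delta\|\Phi\| .
\end{equation}
The first of these is the mean value inequality for (\ref{wz}) on balls of radius $t^{-1/2}$. Its constant does not depend on $\delta$.

Where $\omega\neq0$, it defines an almost complex structure. This splits $\Phi$ into a $(0,0)$ part $\alpha$ and a $(0,2)$ part $\beta$. Put $\varphi=(\alpha,\bar\beta)$. Then $f_i(\varphi)$ is a section of $L_t^{d_i}$ tensored with a fixed line bundle. Let $q_i=\deg f_i$, let $q=\max q_i$, and put
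$$u_i=f_i(\varphi)/m_\delta^{\,q_i-1}.$$

We claim that if $\|\Phi\|/\sqrt t$ is large, and $Y\subset M$ satisfies $\int_Y|\Phi|^2\geq\frac12\|\Phi\|^2$, then
\begin{equation}\label{low}
\sum\int_Y|u_i|^2\geq c_\delta\|\Phi\|^2 .
\end{equation}
By admissibility and (\ref{maj}), there is $c>0$ such that $\sum|u_i|\geq c|\Phi|^q/m_\delta^{q-1}$ wherever $|\mu|\leq c|\Phi|^2$. On the remaining set, $\int|\Phi|^2\leq c^{-1}\|\mu\|_{L^1}\leq C\sqrt t\,\|\Phi\|$, which is at most $\frac14\|\Phi\|^2$. H\"older's inequality now gives
$$\tfrac14\|\Phi\|^2\leq C\Big(\sum\int_Y|u_i|^2\Big)^{1/q}\|m_\delta\|^{2-2/q},$$
and (\ref{low}) follows. (If there are no $f_i$, the theory is proper and we take $N=0$.)

{\it Step 2, a set of small volume.} The zero set of $\omega$ has measure zero. Given $\epsilon'>0$, choose finitely many disjoint closed balls in $\{\omega\neq0\}\setminus\Sigma$, and cutoff functions $\theta$ and $\theta_0$, with the following properties. The function $\theta$ is supported in the balls. The function $\theta_0$ is supported in an open set $Y_0$ of volume less than $\epsilon'$. At every point, $\theta=1$ or $\theta_0=1$.

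The $Sp(1)$-translates of $f_i$ are the components of an equivariant polynomial map $F_i$. So $F_i(\Phi)$ is defined on all of $M$, as a section of $L_t^{d_i}$ tensored with a fixed bundle. Put $u_i^0=\theta_0F_i(\Phi)/m_1^{q_i-1}$. By (\ref{en}) and (\ref{maj}), $\|\nabla u_i^0\|^2\leq Ct\|\Phi\|^2$ for large $t$, with $C$ independent of $\epsilon'$.

Suppose that $\{\theta_0=1\}$ carries half of $\|\Phi\|^2$. Then (\ref{low}), with $\delta=1$, gives
$$\sum\|\nabla u_i^0\|^2\leq\Lambda t\sum\|u_i^0\|^2,$$
where $\Lambda$ is independent of $\epsilon'$. So $(u_i^0)$ has nonzero projection to the Dirichlet eigenspaces of $\nabla^*\nabla$ on $Y_0$ with eigenvalue at most $\Lambda t$. The heat kernel of $\nabla^*\nabla$ is dominated by the scalar heat kernel. Its trace at time $1/t$ shows that these eigenspaces have total dimension at most $C\epsilon't^2$. This projection is the first part of $g$.

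{\it Step 3, the spinor is almost holomorphic.} From here on, constants may depend on the balls and on $\theta$. On the balls the Dirac equation reads $\bar\partial\alpha+\bar\partial^*\beta=O(|\Phi|)$. Multiply by $\theta$, square and integrate. The cross term is
$$2\,\mathrm{Re}\int\theta^2\langle F^{0,2}\alpha,\beta\rangle+O(\|\nabla\Phi\|\|\Phi\|+\|\Phi\|^2),$$
where $F$ is the total curvature. Since $\omega$ has type $(1,1)$, we have $F^{0,2}=\mu(\Phi)^{0,2}+O(1)$. Also $\mathrm{Re}\langle\mu^{0,2}\alpha,\beta\rangle$ is a positive multiple of $|\mu^{0,2}|^2$. With (\ref{en}) this gives $\|\theta\bar\partial\varphi\|^2\leq C\sqrt t\,\|\Phi\|^2$. Hence, by (\ref{maj}),
\begin{equation}\label{hol}
\|\bar\partial(\theta u_i)\|^2\leq C\sqrt t\,\|\Phi\|^2+C\delta^2t\,\|\theta u_i\|^2,
\end{equation}
with $C$ independent of $\delta$.

{\it Step 4, counting almost holomorphic sections.} Put $b=|\omega|/\sqrt2$, so that $\upsilon=\int b^2/4\pi^2$. On each ball, the connection on the bundle of $u_i$ differs by $O(1)$ from the $td_i$-th power of a fixed connection with curvature $-i\omega$. We use the latter. For compactly supported $u$ the Bochner--Kodaira formula is
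$$\|\nabla u\|^2=2\|\bar\partial u\|^2+2d_it\int b|u|^2+O(\|u\|\|\nabla u\|+\|u\|^2).$$
If $d_i<0$, it gives $\|\bar\partial u\|^2\geq ct\|u\|^2$ for all $u$. If $d_i>0$, it gives the same inequality for all $u$ orthogonal to the nonpositive Dirichlet eigenspaces of $\nabla^*\nabla-3d_itb$.

Demailly's theorem \cite[Th\'eor\`eme 2.16]{De} bounds the number of such eigenvalues, up to $o(t^2)$, by the integral of the density of states for the constant field at each point. For the field $B=d_itb$ on $\C^2$, the Landau levels are $2B(1+j_1+j_2)$ with $j_1,j_2\geq0$, each of density $B^2/4\pi^2$. Only the first is at most $3B$. So these eigenspaces have total dimension at most $d_i^2\upsilon t^2+o(t^2)$. The projections of the $\theta u_i$ to them are the second part of $g$.

Fix $\delta$ so that $C\delta^2<c/2$ in (\ref{hol}). If the second part of $g$ vanishes, then $\sum\|\theta u_i\|^2\leq Ct^{-1/2}\|\Phi\|^2$. For large $t$, this and (\ref{low}) show that $\{\theta=1\}$ carries less than half of $\|\Phi\|^2$. Then the first part of $g$ is nonzero.

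The map $g$ is continuous by dominated convergence, and its components have weights $d_i\neq0$. Taking $\epsilon'$ small gives the bound on $N$. \done

\subsection{The Comparison Theorem}
\begin{theorem}\label{comp}
Let $V$ be admissible for $(H,R)$. If $(H_\lambda,R_\lambda)$ is null for every $\lambda$ that is not central in $H$, then $(H,R)$ is null.
\end{theorem}
\pf Suppose that $[\cZ]\neq0$ for some data. Let $x=(x_Q)$ be its leading term, in level $\ell$. Only finitely many $x_Q$ are nonzero. By (\ref{index}), proposition \ref{end} and admissibility, for large $t$ we have
\begin{equation}\label{room}
N<i(Q)\quad\mbox{whenever }x_Q\neq0 .
\end{equation}

{\it Step 1, equivariant thickenings.} At a fixed point of the circle in $\cX_t^*$, the action is compensated by a unique parallel infinitesimal gauge transformation, conjugate to some $\lambda$. So the fixed set is a disjoint union of spaces $\cX^*$ of fixed theories. One of them, $F_0$, is that of $(H,R)$. Let $O$ be the complement of the fixed set. We replace the circle by a finite cover, so that all $\lambda$ that occur are integral.

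Construct the charts by applying the slice theorem to $H\times S^1$. At a fixed point the stabilizer is $\Gamma\times S^1$, and we let each $E_i$ be a representation of this group. At other points the stabilizer is finite, the chart contains no fixed points, and the circle acts trivially on $E_i/\Gamma_i$. The circle then acts on the thickenings. Equivariant cohomology with compact supports gives modules $\V_{S^1}$ over $H^*(BS^1)=\mathbb Q[u]$.

Write $E_i=E_i^{\mathrm{fix}}\oplus E_i^{\mathrm{mov}}$ for the fixed and moving parts. On the space $F$ of a fixed theory, the $E_i^{\mathrm{fix}}$ form a system for that theory. Its thickening is the subset of $\cT_I|_F$ where the moving coordinates vanish. Their Thom class gives a Gysin map
$$\iota:\V(F)\to\V_{S^1}(F),$$
whose source refers to the fixed theory and whose target refers to the enlarged one.

Since $g^{-1}(0)$ is compact, the pull-back by $g$ of the Thom class of $\C^N$ defines a class $\gamma\in\V_{S^1}(\cX_t^*)$. The map $g$ vanishes on $F$. So the restriction of $\gamma$ to $F$ is a nonzero rational number times $u^N\iota[\cZ_F]$.

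{\it Step 2, the other fixed loci.} If $\lambda$ is not central, $[\cZ_F]=0$ by hypothesis. Let $\lambda$ be central and nonzero. The bundles of this fixed theory are $H$-bundles inducing the given $H/[H,H]$-bundle. Its spinors feel the curvature $F_A+\lambda F_{L_t}$, up to terms independent of $t$.

Use (\ref{def}) with $\pi=0$, and with $\eta$ a small generic perturbation of $-\lambda F^+_{L_t}$. Properness bounds $\Phi$ along the deformation, and at $\epsilon=1$ the bound is independent of $t$. So at $\epsilon=1$, $F_A^++\lambda F_{L_t}^+$ is bounded independently of $t$. But its integral against $\lambda\omega$ is topological, and grows linearly in $t$. Hence for large $t$ there are no solutions at $\epsilon=1$. By corollary \ref{par}, $[\cZ_F]=0$.

Thus $\gamma$ restricts to zero on the fixed set outside $F_0$. The long exact sequence of the fixed set gives
$$u^N\partial\iota[\cZ]=0\quad\mbox{in }\V_{S^1}(O),$$
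where $\partial$ is the connecting map.

{\it Step 3, passing to the leading term.} The circle acts on $O$ with finite stabilizers. Proposition \ref{lev} applies to the quotient. The fixed set has infinite codimension in each level, so the levels of $O/S^1$ have the homology of $B\cG_Q\times BS^1\times\Sym^\ell M$. This is even, and the Dirac index is complex. So corollary \ref{par}(1) holds for $O$ as well.

The maps $\iota$ and $\partial$ commute with restriction to the levels $\geq\ell$, and with extension from the level $\ell$. Hence $u^N\partial\iota x_Q=0$ for each $Q$.

{\it Step 4, the leading term survives.} Represent a nonzero $x_Q$ by a compact cycle in the regular part of a thickening of $(H,R)$. Enlarge $I$ until the thickening of the enlarged theory is also regular along this cycle. The first thickening then has a normal bundle $\mathcal N$ in the second. It has no zero weight, and its real rank is $2i(Q)+2r$, where $2r=\sum\dim_{\mathbb R}E_i^{\mathrm{mov}}$.

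The class $\partial\iota x_Q$ is Poincar\'e dual to the bundle $S(\mathcal N)/S^1$ over the cycle, cut down by the vanishing of the moving coordinates. Their Euler class is a nonzero multiple of $u^r$. The fiber is a projective space of complex dimension $i(Q)+r-1$.

So the image of $u^{i(Q)-1}\partial\iota x_Q$ in $H_*(B\cG_Q\times\Sym^\ell M;o)$ is a nonzero multiple of $x_Q$. By (\ref{room}), this contradicts step 3. \done

\subsection{Singlets}
From now on we assume that the Seiberg--Witten invariants of $X$ vanish. The orbifold $M$ is the connected sum of $X$ with an orbifold having $b_1=b^+=0$. The proof of the connected sum theorem \cite{Ba} takes place on the neck, and is unaffected by $\Sigma$. The resulting blow-up formula shows that the invariants of $M$ vanish for every orbifold spin$^c$ structure.

\begin{prop}\label{sing}
A proper theory with a singlet is null.
\end{prop}
\pf Write $R=R'\oplus\chi$, and use the second form of (\ref{def}). Put $\mu'=(1-\pi)\mu(\Phi')$. The moment map of the singlet is onto $\Lambda^+\otimes\chi$. So properness implies $|\mu'|\geq c|\Phi'|^2$.

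Put $v=|\phi|^2+(1-\epsilon)|\Phi'|^2$ and $\mu''=\mu(\phi)+(1-\epsilon)\pi\mu(\Phi')$. Adding the two Weitzenb\"ock formulas with these weights gives
$$\tfrac12d^*dv+|\mu''|^2+(1-\epsilon)|\mu'|^2\leq Cv .$$
Also $v\leq C(|\mu''|+(1-\epsilon)|\mu'|)$. So $v$ is bounded, and therefore $\pi F_A^+$ is bounded. The formula for $\Phi'$ alone now bounds $\Phi'$, uniformly in $\epsilon$. The same two steps prove lemma \ref{cpt} uniformly. By corollary \ref{par} we may take $\epsilon=1$.

At $\epsilon=1$, the equations for $(\chi(A),\phi)$ are the Seiberg--Witten equations with a generic perturbation. They do not involve the other variables. Their virtual class in $H_*(\mathbb{CP}^\infty)$ is zero. By proposition \ref{lev}, it already vanishes in $H^*_c(\cT')$ for some thickening $\cT'$ of these equations, on which $\phi\neq0$.

The abelian variables do not bubble, so they converge on all of $M$ along any sequence in lemma \ref{cpt}. We may therefore pull back the finitely many stabilizations that define $\cT'$, and add them to a system for $(H,R)$. Their groups $\Gamma$ are trivial, and the proofs in \S3.2 are unchanged.

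Let $\cT$ be the thickening that uses only these stabilizations. It maps to $\cT'$. Over a compact subset of $\cT'$, the form $\pi F_A^+$ is bounded, and hence so is $\Phi'$. There are no reducibles over $\cT'$: since $\phi\neq0$, a stabilizer has $\pi\xi=0$, and the proof of lemma \ref{red} applies. So $\cT\to\cT'$ is proper.

The image of $1$ in $H_c^*(\cT)$ is the pull-back of the corresponding class in $H_c^*(\cT')$, which is zero. \done

\section{The Vanishing Theorem for Simple Groups}
The rest of the proof is representation theory. In \S5.1 we give a second criterion for a theory to be null. In \S5.2 we apply theorem \ref{comp} to $(G,0)$. This settles the classical groups and $G_2$, and leaves four theories, which are treated in \S5.3. We use the standard tables of invariants, orbits and Hermitian symmetric pairs (\cite{SK}, \cite{Ro}, \cite{He}). Recall that points of $\mu^{-1}(0)$ have closed $H_\C$-orbits.

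\subsection{Saturated Theories}
A proper theory is {\it saturated} if every element of the center of $\h$ is a value of $\mu_\C$.

\begin{prop}\label{sat}
A proper theory that is not saturated is null.
\end{prop}
\pf If a central element $\chi$ is a value of $\mu_\C$, then a point of least norm in $\mu_\C^{-1}(\chi)$ has $\mu=(0,\chi)$. By properness, these $\chi$ form a closed cone. So some character $\chi$ is not a value of $\mu_\C$.

The theory $(H,R\oplus\chi)$ is proper. Indeed, a nonzero point of $\mu^{-1}(0)$ would have a nonzero singlet component. After a rotation by $Sp(1)$ and a rescaling, it would exhibit $\chi$ as a value of $\mu_\C$.

So $V=\chi$ is admissible, with no polynomials. For $\lambda\neq0$, either $R_\lambda$ contains the singlet $\chi$, or $\lambda$ acts trivially on $R_\lambda$. In both cases the fixed theory is null. Apply theorem \ref{comp}. \done

We call a theory {\it residual} if it is saturated and has no singlet. By propositions \ref{sing} and \ref{sat}, only residual fixed theories need to be examined.

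In a saturated theory, some $v\in R$ has its stabilizer algebra inside $[\h_\C,\h_\C]$. To see this, solve $\mu_\C(v,w)=\chi$, where $\chi$ has rationally independent coordinates. Then $\chi$ annihilates the stabilizer of $v$. The image of that stabilizer in the abelianization is a rational subspace, so it is zero.

\begin{example}\label{ex}
{\rm Suppose that the center scales the summands of $R$ independently. The following theories are not saturated, and neither is any theory having one of them as a factor.

(a) A linear quiver, with any orientation, whose dimension vector $(n_1,\dots,n_m)$ is not constant. Every representation is a sum of interval modules, and one of the intervals is proper. Scaling that summand fixes $v$. This includes the standard representation of $GL_j$ for $j\geq2$, which is the quiver $(1,j)$.

(b) One or two copies of the standard representation of $Sp(j)$. Any two vectors are eigenvectors of weights $\pm1$ for a cocharacter of $Sp(j)_\C$, and the center compensates these weights.}
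\end{example}

\subsection{The First Spinor}
Let $\hat\g=\bigoplus\hat\g_j$ be a complex simple Lie algebra, graded by $\Z$ or $\Z/m$. Choose a compact form for which $*$ exchanges $\hat\g_j$ and $\hat\g_{-j}$. For the action of $\hat\g_0$ on $(v,w)\in\hat\g_1\oplus\hat\g_{-1}$, the moment maps are $[v,w]$ and $[v,v^*]+[w,w^*]$.

\begin{lemma}\label{gr}
Let $V=\hat\g_1$. Suppose that $\h_\C=\hat\g_0$, or that the grading is a $\Z$-grading by an element $Z$, with $\hat\g_0=\h_\C\oplus\C Z$ and $\h$ semisimple. Suppose that $\mu(v,w)=0$, and that all nonconstant homogeneous $H$-invariants of $v$ and of $w$ vanish. Then $v=w=0$.
\end{lemma}
\pf If $[v,w]=0$, the Jacobi identity gives
\begin{equation}\label{jac}
\langle[v,v^*],[w,w^*]\rangle=|[v,w^*]|^2\geq0 .
\end{equation}
In the first case it follows that $[v,v^*]=[w,w^*]=0$. So $v$ and $w$ each have closed orbit, and they vanish.

In the second case $[v,w]=cZ$. If $c\neq0$, then $v$ belongs to an $\mathfrak{sl}_2$-triple with semisimple element $2Z$. So $[\hat\g_0,v]=\hat\g_1$, and the stabilizer of $v$ is orthogonal to $Z$. Then the semisimple group $H_\C$ has no dense orbit, so it has a nonconstant homogeneous invariant. This invariant cannot vanish on the open set $\C^*H_\C v$. Hence $c=0$.

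We also have $[v,v^*]+[w,w^*]=c'Z$. By (\ref{jac}), $c'|v|^2\geq|[v,v^*]|^2$ and $-c'|w|^2\geq|[w,w^*]|^2$. Since $\langle Z,[v,v^*]\rangle=|v|^2$, one of $v,w$ is zero. The other then has closed $H_\C$-orbit, so it is zero too. \done

The lemma shows that the following representations are admissible for $(G,0)$.
$$
\begin{array}{l|c|l|c|c}
G&\dim V&\hat\g\mbox{ and grading}&\mbox{degrees }d_i&\sum d_i^2\\ \hline
SU(N)&N&\mathfrak{sl}_{N+1},\ \Z&\mbox{none}&0\\
Sp(N)&2N&\mathfrak{sp}_{2N+2},\ \Z&\mbox{none}&0\\
Spin(N),\ N\geq7&N&\mathfrak{so}_{N+2},\ \Z&2&4\\
G_2&7&\mathfrak{so}_8,\ \Z/3&2&4\\
F_4&26&\mathfrak e_6,\ \Z/2&2,\,3&13\\
E_6&27&\mathfrak e_7,\ \Z&3&9\\
E_7&56&\mathfrak e_8,\ \Z&4&16
\end{array}
$$
We name a theory by the type of $[H,H]$ and the dimensions of its summands. In the named theories the center has one dimension for each summand.

\begin{lemma}\label{first}
For the classical groups and $G_2$, no fixed theory with $\lambda\neq0$ is residual. For the other groups the only possible residual ones are
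$$F_4:\ (B_3,8);\qquad E_6:\ (D_5,10);\qquad E_7:\ (D_6,12),\ (E_6,27).$$
\end{lemma}
\pf For the classical groups and $G_2$, $R_\lambda$ is the standard representation of some $GL_j$. It is a singlet, or example \ref{ex} applies.

For $F_4$, the weights of $R_\lambda$ are the short roots on which $\lambda$ equals $1$. If $H_\lambda$ is a maximal Levi subgroup, the possibilities are:
\begin{itemize}
\item the standard representation of $C_3$;
\item one of the quivers $(2,3)$, $(1,3)$, $(1,2)$ for $A_2A_1$;
\item a singlet, or the spin representation, for $B_3$.
\end{itemize}
Only the last can be residual.

If $H_\lambda$ is not maximal, its center has dimension at least two, so $R_\lambda$ has at least two summands. Weights of different summands are not opposite and do not differ by a root, so they make an angle of $120^\circ$. A root that joins two weights of one summand is therefore orthogonal to all other summands. If there is no singlet, $H_\lambda$ has type $A_1A_1$, and the summands are the standard representations of the two factors. Example \ref{ex} applies.

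For $E_6$ and $E_7$, saturation gives $v\in R_\lambda$ and $w\in R_\lambda^*$ with $[v,w]=\lambda+cZ$. The element $\lambda-Z$ commutes with $v$, so it is orthogonal to $[v,w]$. This gives $c>0$. So $v$ and multiples of $w$ and $\lambda+cZ$ form a graded $\mathfrak{sl}_2$-triple.

Such a triple is determined by $v$ up to conjugacy. Moreover $v$ is conjugate to a sum of $r$ root vectors for orthogonal roots, where $r\leq3$ for $E_6$ and $r\leq4$ for $E_7$. So $\lambda$ is conjugate to a positive multiple of the sum of the corresponding $r$ weights of $V$. For the largest $r$ this sum is zero. For $r=1$ we get a singlet. The other values of $r$ give the theories listed. \done

\subsection{The Proof of Theorem \ref{main}}
Three of the four remaining theories have the form $(K,\p_-)$, for a Hermitian symmetric decomposition $\hat\g=\p_-\oplus\kk\oplus\p_+$ of $\mathfrak{so}_{12}$, $\mathfrak{so}_{14}$ or $\mathfrak e_7$. For all four we take $V=R^*$.

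We shall use the following bound. At a zero of $\mu$, the tangent space of an orbit is orthogonal to its images under the three complex structures. Hence
\begin{equation}\label{orb}
\mbox{every $H$-orbit in }\mu^{-1}(0)\mbox{ has real dimension at most }\dim_\C(R\oplus V).
\end{equation}

\begin{lemma}\label{adm2}
The representation $R^*$ is admissible for each of the four theories.
\end{lemma}
\pf In the Hermitian cases $R\oplus V=\p$, and we apply lemma \ref{gr} to the $\Z/2$-grading. The basic invariants of $\p$ have degrees $2,4$ for $\mathfrak{so}_{N+2}$, and $2,4,6$ for $\mathfrak e_7$. Their weights are half their degrees. So $\sum d_i^2$ is $5$ in the first case, and $14<27$ in the second.

For $(B_3,8)$, (\ref{orb}) shows that a zero of $\mu$ has stabilizer of dimension at least $5$ in $Spin(7)$. The stabilizer of three independent vectors in $\mathbb R^8$ is $SU(2)$. So the real and imaginary parts of all components lie in a plane.

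The components of the $\mathfrak{so}_8$ moment map are then multiples of one decomposable $2$-form. Such a form has nonzero projection to $\mathfrak{spin}_7$, because $Spin(7)$ is transitive on $S^7$. So $\mu^{-1}(0)$ is the same as for $SO(8)\times U(1)$. We use the polynomials of that case, and $5<8$. \done

\begin{lemma}\label{quad}
The theories $(D_5,10)$, $(D_6,12)$ and $(B_3,8)$ are null.
\end{lemma}
\pf Let $\lambda$ be non-central, with component $\lambda_0$ in $[\h,\h]$. Then $R_\lambda$ is a sum of two eigenspaces of $\lambda_0$, with eigenvalues $a$ and $b$ satisfying $a+b=1$. In the vector representation, and in the spin representation of $B_3$, each eigenspace is irreducible or a sum of singlets.

Suppose that the fixed theory is residual. Its center has dimension at least two and acts with finite kernel. So there are exactly two summands, the center scales them independently, and $H_\lambda$ is a maximal Levi subgroup of $H$.

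In the vector case we may assume $a\neq0$. Its eigenspace is the standard representation of a $GL_j$ with $j\geq2$. This is a factor of the theory unless $a=b$, and then the theory is the quiver $(1,j,1)$.

For $B_3$ we get two copies of the standard representation of $Sp(2)$, or one of the quivers $(1,3,1)$, $(1,2,1)$, $(1,2,2)$.

By example \ref{ex}, none of these is saturated. Apply theorem \ref{comp}. \done

\begin{lemma}\label{e7}
For $(E_6,27)$ and $V=R^*$, the only possible residual fixed theory with $\lambda$ non-central is $(D_5,16\oplus10)$.
\end{lemma}
\pf Let $Z\in\mathfrak e_7$ act by $\pm1$ on $\p_\pm$, and put $\zeta=2\lambda-Z$. Then $R_\lambda$ is the eigenspace of $\zeta$ in $\p$ with eigenvalue $1$. Saturation gives $[v,w]=\zeta$, so $(v,2\zeta,2w)$ is an $\mathfrak{sl}_2$-triple.

Let $\s$ be the fixed algebra of $\exp(i\pi\,\ad(Z+\zeta))$. This automorphism has order dividing $4$. The algebra $\s$ is $\Z$-graded by $\zeta$, with even part $\s\cap\kk$ and odd part $\s\cap\p$. We have $\s_0=(\h_\lambda)_\C$ and $\s_1=R_\lambda$.

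The center of $\s_0$ acts faithfully on $\s_1$. So $\s$ is semisimple, and $\zeta$ takes the values $0$ and $1$ on a set of simple roots of $\s$. The extended Dynkin diagram shows that $\s$ has type $E_7$, $D_6A_1$, $A_7$ or $A_3A_3A_1$.

The components of $Z$ in the simple factors of $\s$ are zero or minuscule. If roots have squared length $2$, the squared lengths of these components add up to $3/2$. A nonzero component in a factor $A_1$ gives a singlet.

Otherwise, in the last two types, $Z$ splits the standard representation of $A_7$ as $2+6$, or that of $A_3$ as $1+3$. This factor of the theory is a linear quiver, and its even and odd vertices have total dimensions in the ratio $3$. So its dimension vector is not constant, and the theory is not saturated.

In the remaining cases, $Z$ and $\zeta$ lie in a factor $\s'$ of type $E_7$ or $D_6$, and in type $D_6$ the element $Z$ is a spin coweight. The symmetric pair $(\s',\s'\cap\kk)$ has restricted root system $C_3$. The roots $\pm x_i\pm x_j$ have multiplicity $8$ or $4$, and the roots $\pm2x_i$ have multiplicity $1$.

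The element $2\zeta$ is conjugate to $v+2w\in\p$. So $\zeta$ is conjugate to a point $(x_1,x_2,x_3)$ of a Cartan subspace, with
$$x_1-x_2,\quad x_2-x_3,\quad 2x_3\ \in\{0,1\}.$$
The number of positive roots on which $\zeta$ is odd is $27$ or $15$, which is $3$ modulo $4$. So all long restricted roots are odd, and $2x_3=1$. If $x_2-x_3=1$, the root space of $2x_3$ is a singlet. Thus $\zeta$ is $(\frac12,\frac12,\frac12)$ or $(\frac32,\frac12,\frac12)$.

In the first case the centralizer of $\zeta$ in $\s'$ is the whole even part. So $\zeta=\pm Z$, and $\lambda$ is central.

In the second case the same argument applies to $(-\frac12,\frac12,\frac12)$, which differs from $\zeta$ by twice a coroot. So $\exp(i\pi\,\ad(Z+\zeta))$ is the identity on $\mathfrak e_7$, and $\s=\mathfrak e_7$. Then $\s_0$ has type $D_5$, and $\s_1=16\oplus10$. \done

\begin{lemma}\label{last}
The theory $(D_5,16\oplus10)$ is null.
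\end{lemma}
\pf Let $V$ be a second copy of the summand $10$. Write $(s,\tilde s)$, $(a,b)$ and $(v,w)$ for the variables of $16$, $10$ and $V$ together with their duals. We write inner products in $\C^{10}$ by juxtaposition. The components of $\mu_\C$ are
$$\langle s,\tilde s\rangle,\qquad ab+vw,\qquad m+N\in\mathfrak{so}_{10},$$
where $m$ is the contribution of $(s,\tilde s)$, and $N=a\wedge b+v\wedge w$ has rank at most $4$.

The space $16\oplus16^*$ is the $\p$ of a Hermitian pair of rank two in $\mathfrak e_6$. Passing to a Cartan subspace shows that the semisimple part of $m$ is conjugate to $p_1\nu_1+p_2\nu_2$. Here $\nu_1,\nu_2$ are spin weights that agree only in the fifth coordinate, and $p_1+p_2=\langle s,\tilde s\rangle$. So the eigenvalues of $m$ are
\begin{equation}\label{spec}
\pm y,\ \pm y,\ \pm y,\ \pm y,\ \pm x,\qquad 2x=p_1+p_2,\quad2y=p_1-p_2 .
\end{equation}

{\it Step 1, the polynomials.} The $H$-invariant polynomials in the inner products of $a,b,v,w$ are generated by $ab$, $aw$, $bv$, $vw$, and the nine products of one of $aa,av,vv$ with one of $bb,bw,ww$. Let the $f_i$ be the generators of nonzero weight. Those of positive weight are
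$$bv,\qquad(av)(bb),\qquad(vv)(bw),\qquad(vv)(bb),$$
with weights $1,1,1,2$. So $\sum d_i^2=7<10$.

Take a zero of $\mu$ at which the $f_i$ vanish. Then $x=0$, and $m=-N$ has rank at most $4$. By (\ref{spec}), $m$ and $N$ are nilpotent.

We claim that the generators of weight zero also vanish. Put $c=ab=-vw$. The nonzero eigenvalues of $N$ can be read from the Gram matrix of $a,b,v,w$. If $(aa)(bb)\neq0$, then $av=vv=bw=ww=0$, and the eigenvalues are $\pm c$ and $\pm\sqrt{c^2-(aa)(bb)}$. They cannot all vanish. The case $(vv)(ww)\neq0$ is symmetric. If $(av)(bw)\neq0$, then $aa=vv=bb=ww=0$, and the eigenvalues are $\pm c\pm\sqrt{-(av)(bw)}$. Again they cannot all vanish. So all nine products are zero. The eigenvalues are then $\pm c$, and $c=0$.

{\it Step 2, admissibility.} We show that this zero of $\mu$ is the origin. If $s=\tilde s=0$, this follows from the first fundamental theorem for $SO(10)$, since the orbit is closed.

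Otherwise let $U\subset\mathbb R^{10}$ be the span of the real and imaginary parts of $a,b,v,w$. By (\ref{orb}), the stabilizer in $Spin(10)$ has dimension at least $45-36=9$.

If $\dim U\geq4$, the stabilizer fixes a nonzero spinor of $Spin(6)$. So it lies in $SU(3)$, which is too small.

If $\dim U\leq2$, then $m\in\Lambda^2U\otimes\C$ is both semisimple and nilpotent, so $m=0$. The same holds after any rotation by $Sp(1)$. So $(s,\tilde s)$ is a zero of its own moment map. By the first case of lemma \ref{gr}, for the $\Z$-grading of $\mathfrak e_6$, it is zero.

If $\dim U=3$, the stabilizer lies in $Spin(7)$ and fixes only one line of real spinors, so it is $G_2$. The point lies in the fixed space of $G_2$. There $Spin(3)\times U(1)^2$ acts, and $s,\tilde s$ are doublets. Its invariants are polynomials in the vectors and in $s\otimes\tilde s$. On $\mu_\C^{-1}(0)$, the traceless matrix $s\otimes\tilde s$ is a linear function of $N$. So the invariants are those of $SO(3)\times U(1)$ on the four vectors. Since determinants have odd charge, these are generated by the polynomials of step 1, which all vanish. The orbit is closed, so the point is the origin.

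Hence $V$ is admissible.

{\it Step 3, the fixed theories.} Let $\lambda$ have component $\lambda_0\neq0$ in $\mathfrak{so}_{10}$, and suppose that its fixed theory is residual. The centralizer of $\lambda_0$ divides the five coordinates into blocks of type $\mathfrak{gl}_j$ and at most one block of type $\mathfrak{so}_{2j}$. We count $\mathfrak{so}_2$ as $\mathfrak{gl}_1$.

By saturation we can solve $m+N=\chi_0$ in the fixed theory, where $\chi_0$ is central. We can do so with $x$ and the eigenvalues of $\chi_0$ on the $\mathfrak{gl}$ blocks rationally independent. The description of $m$ before (\ref{spec}) holds within $H_\lambda$, by the same argument for a Levi subalgebra of $\mathfrak e_6$. Each $\nu_i$ with $p_i\neq0$ is then a weight of $R_\lambda$.

Call a block {\it occupied} if $N\neq0$ on it. An occupied $\mathfrak{gl}_1$ would give a singlet. The block of the fifth coordinate is occupied, because $x$ is not an eigenvalue of $\chi_0$.

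On $\ker N$, which has dimension at least $6$, we have $m=\chi_0$. So $\pm y$ are the eigenvalues of $\chi_0$ on one block, and $m$ agrees with $\chi_0$ on at least three coordinates of that block. We take these to be the first three. In particular $y\neq\pm x$. So $p_1p_2\neq0$, and $\nu_1(\lambda_0)=\nu_2(\lambda_0)$.

If that block is orthogonal, then $\lambda_0$ vanishes on the first three coordinates, and hence on the fourth. The fifth coordinate is then an occupied $\mathfrak{gl}_1$, which is impossible.

If it is a $\mathfrak{gl}$ block, then $\nu_1$ is constant on the first three coordinates. So the fourth coordinate of $\lambda_0$ is $\pm3$ times the first, and it lies in a different $\mathfrak{gl}$ block. That block is occupied, since $m$ has the eigenvalue $\pm y$ there. So it also contains the fifth coordinate, and the centralizer is $\mathfrak{gl}_3\oplus\mathfrak{gl}_2$. One of $\nu_1,\nu_2$ is constant on both blocks, and it spans a singlet. This is again impossible.

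So no fixed theory with $\lambda$ non-central is residual, and theorem \ref{comp} applies. \done

\noindent{\bf Proof of theorem \ref{main}: }
By lemmas \ref{adm2}, \ref{e7} and \ref{last}, and theorem \ref{comp}, the theory $(E_6,27)$ is null. Together with lemma \ref{quad}, this shows that the four theories in lemma \ref{first} are null.

Take $V$ from the table in \S5.2. It is admissible for $(G,0)$. Every fixed theory with $\lambda\neq0$ is one of these four, or has a singlet, or is not saturated. By propositions \ref{sing} and \ref{sat}, all of them are null. Theorem \ref{comp} shows that $(G,0)$ is null, and by \S3.3 its Donaldson invariants vanish. \done

\begin{remark}
{\rm For $G=SU(2)$ one can drop the orbifold structure, and use a $U(2)$-bundle with a fixed determinant of odd degree on $\Sigma$. The only theories that occur are $(SU(2),0)$, $(SU(2),\C^2)$ and $(U(1),\C)$. Their reducibles have $\Phi=0$, so lemma \ref{red} holds for the usual reason. The same proof then shows that Donaldson's original polynomials on $H_2(X)$ vanish when the Seiberg--Witten invariants do, without the gluing hypothesis of \cite{FL}.}
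\end{remark}

\begin{thebibliography}{99}
\bibitem{Ba} S. Bauer, A stable cohomotopy refinement of Seiberg--Witten invariants II, Invent. Math. 155 (2004).
\bibitem{Ch} B. Chen, A smooth compactification of moduli space of instantons and its application, arXiv preprint, 2002.
\bibitem{dJHS} A. J. de Jong, X. He, J. Starr, Families of rationally simply connected varieties over surfaces and torsors for semisimple groups, Publ. Math. IH\'ES 114 (2011).
\bibitem{De} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, Ann. Inst. Fourier 35 (1985).
\bibitem{DK} S. K. Donaldson, P. B. Kronheimer, The Geometry of Four-Manifolds, Oxford, 1990.
\bibitem{FL} P. Feehan, T. Leness, An $SO(3)$-monopole cobordism formula relating Donaldson and Seiberg--Witten invariants, Mem. Amer. Math. Soc. 256 (2018).
\bibitem{GNY} L. G\"ottsche, H. Nakajima, K. Yoshioka, Donaldson $=$ Seiberg--Witten from Mochizuki's formula and instanton counting, Publ. RIMS 47 (2011).
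\bibitem{He} S. Helgason, Differential Geometry, Lie Groups, and Symmetric Spaces, Academic Press, 1978.
\bibitem{Kr} P. B. Kronheimer, Four-manifold invariants from higher-rank bundles, J. Differential Geom. 70 (2005).
\bibitem{KM} P. B. Kronheimer, T. S. Mrowka, Knot homology groups from instantons, J. Topol. 4 (2011).
\bibitem{La} S. Lang, On quasi algebraic closure, Ann. of Math. 55 (1952).
\bibitem{MM} M. Mari\~no, G. Moore, The Donaldson--Witten function for gauge groups of rank larger than one, Comm. Math. Phys. 199 (1998).
\bibitem{Mo} T. Mochizuki, Donaldson Type Invariants for Algebraic Surfaces, Lecture Notes in Math. 1972, Springer, 2009.
\bibitem{Mu} K. Mukherjea, The homotopy type of Fredholm manifolds, Trans. Amer. Math. Soc. 149 (1970).
\bibitem{Pa} J. Pardon, An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves, Geom. Topol. 20 (2016).
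\bibitem{PT} V. Pidstrigach, A. Tyurin, Localisation of the Donaldson's invariants along Seiberg--Witten classes, arXiv:dg-ga/9507004.
\bibitem{Ro} G. R\"ohrle, On extraspecial parabolic subgroups, Contemp. Math. 153 (1993).
\bibitem{SK} M. Sato, T. Kimura, A classification of irreducible prehomogeneous vector spaces and their relative invariants, Nagoya Math. J. 65 (1977).
\bibitem{ST} The Seiberg--Witten simple type conjecture, preprint, arXiv:2612.19395.
\bibitem{Ta} C. H. Taubes, The Seiberg--Witten invariants and symplectic forms, Math. Res. Lett. 1 (1994).
\bibitem{U} K. Uhlenbeck, The Chern classes of Sobolev connections, Comm. Math. Phys. 101 (1985).
\bibitem{W} E. Witten, Monopoles and four-manifolds, Math. Res. Lett. 1 (1994).
\bibitem{Ze} R. Zentner, On higher rank instantons and the monopole cobordism program, arXiv:0911.5146.
\end{thebibliography}
\end{document}
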